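\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[left=1.1in, right=1.1in, top=1in, bottom=.9in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\Qbar{\overline{\QQ}}
\def\preper{\mathrm{PrePer}}
\def\hcrit{h_{\mathrm{crit}}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\Van{\mathrm{Van}}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\numberwithin{equation}{section}

\begin{document}

\title{Counting common preperiodic points of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two complex polynomials of degree $d$ either have the same preperiodic points or share $O(d^4\log d)$ of them. In every odd degree we give explicit pairs with different preperiodic sets which share at least $d^3-2d^2$ preperiodic points. The upper bound follows from a lower bound for the energy pairing of two polynomials in terms of their critical heights, whose dependence on $d$ is optimal up to a factor of $\log d$.
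\end{abstract}
\maketitle

\section{Introduction}

For a polynomial $f(x)\in\CC[x]$ of degree at least $2$, let $f^n$ be its $n$th iterate and let
\[
\preper(f):=\{\alpha\in\CC : \text{the set }\{f^n(\alpha): n\ge 0\}\text{ is finite}\}.
\]
Baker and DeMarco \cite{BD} proved that two such sets are either equal or have finite intersection. Doyle and Hyde \cite[Question 1.2]{DH} raised the quantitative problem.

\begin{question}\label{q main}
If $f$ and $g$ have degree $d$ and $\preper(f)\neq\preper(g)$, how large can $\preper(f)\cap\preper(g)$ be?
\end{question}

DeMarco, Krieger, and Ye \cite{DKY} conjectured that there is a bound depending only on $d$, and they proved this for the family $x^2+c$. After further cases were treated in \cite{MS, DM1}, the conjecture was proved for polynomials by Gong and Yap \cite{GY}, and for rational functions by Ji and Yap \cite{JY} and by DeMarco and Mavraki \cite{DM2}. These proofs of the conjecture give no rate of growth in $d$. In the other direction, Doyle and Hyde \cite[Cor.~1.4]{DH} found pairs sharing $d^2+4d+1$ points for every $d$, and about $d^2+d\log_2 d$ points for infinitely many $d$.

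Our main results answer Question \ref{q main} to within a factor of $d\log d$.

\begin{thm}\label{thm main intro}
There is an effectively computable absolute constant $C$ with the following property. Let $f,g\in\CC[x]$ have degrees between $2$ and $d$, and suppose that $\preper(f)\ne\preper(g)$.
\begin{enumerate}
\item If $\deg f=\deg g=d$, then $|\preper(f)\cap\preper(g)|\le C d^4\log d$.
\item In general, $|\preper(f)\cap\preper(g)|\le C d^5(\log d)^3$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm example intro}
Let $d=2m+1\ge3$, let $p>d$ be a prime, and put
\[
g(x):=1+\frac1p\prod_{i=-m}^{m}(x-i),\qquad f(x):=-g(x).
\]
Then $\preper(f)\neq\preper(g)$, and there is a set of $d^3-2d^2$ complex numbers which both $f$ and $g$ map into itself.
\end{thm}

Following \cite{DH}, let $C_d$ be the supremum of $|\preper(f)\cap\preper(g)|$ over all pairs as in Theorem \ref{thm main intro}.

\begin{cor}
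For all $d\geq 2$ we have $(d-1)^2(d-3)\le C_d\le Cd^5(\log d)^3$.
\end{cor}

\begin{remark}
Our proof of Theorem \ref{thm main intro} does not use the finiteness theorems of \cite{GY,JY,DM2}. It relies on the totally ramified fixed point at infinity, so it does not apply to general rational functions.
\end{remark}

\subsection{The energy pairing}
Suppose now that $f,g\in\Qbar[x]$. Let $\langle f,g\rangle\geq 0$ be the adelic mutual energy of their equilibrium measures \cite{FRL}, which is twice the Arakelov--Zhang pairing of \cite{PST}. We recall the definition in Section \ref{sec energy}. Let $\hcrit(f):=\sum_{f'(c)=0}\hat h_f(c)$ be the critical height of $f$, with critical points counted with multiplicity. Ingram \cite{Ingram} showed that it is comparable to an ample height on moduli space. Put
\[
H(f):=\hcrit(f)+\deg f .
\]
Call the pair $f,g$ \emph{special} if $\preper(f)=\preper(g)$, or if $f$ and $g$ are simultaneously conjugate to monomials $ax^{d_1}$ and $bx^{d_2}$. Throughout the paper, the constants implied by $\ll$, $\gg$, and $O(\cdot)$ are absolute and effective.

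\begin{thm}\label{thm height intro}
Let $f,g\in\Qbar[x]$ have degrees between $2$ and $d$, and suppose that the pair is not special.
\begin{enumerate}
\item If $\deg f=\deg g=d$, then $\displaystyle \langle f,g\rangle\gg \frac{H(f)+H(g)}{d^4\log d}$.
\item In general, $\displaystyle \langle f,g\rangle\gg \frac{H(f)+H(g)}{d^5(\log d)^2}$.
\end{enumerate}
\end{thm}

The exponent $4$ is sharp. For large $p$, the pairs in Theorem \ref{thm example intro} satisfy $\langle f,g\rangle\le 10\,\hcrit(g)/d^4$ (Proposition \ref{prop sharp}). We do not know whether the exponent in Theorem \ref{thm main intro}(1) is sharp, and these examples show that lowering it would take more than a better height inequality.

\begin{question}
Is it true that $C_d= d^{3+o(1)}$?
\end{question}

The strategy of bounding $\langle f,g\rangle$ from above and from below is due to DeMarco, Krieger, and Ye \cite{DKY}, building on \cite{FRL,Fili}. Gong and Yap \cite{GY} obtain a lower bound, with an unspecified dependence on the degrees, from a degeneration argument and a non-archimedean rigidity theorem. To prove rigidity they compare the coefficients of iterates of $f$ and $g$ using the tree of level sets of the Green function, which was introduced over $\CC$ by DeMarco and McMullen \cite{DMc}. We use the same tree, but we estimate directly at every place.

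Here is the idea. If $\langle f,g\rangle$ is small, then any two compositions $A,A'$ of $f$ and $g$ of the same degree $n$ are nearly as small on the Julia set of $f$ as their leading coefficients allow. Cancelling leading terms leaves a polynomial of degree $n-k$, and the product formula shows that it too is nearly extremal, on average over the places. A nearly extremal polynomial must distribute its roots among the pieces of the Julia set in proportion to their masses. This cannot happen for both of the degrees $n$ and $n-k$ if many pieces have mass less than $1/(2k)$, and the critical height measures how many such pieces there are.

Section \ref{sec level} contains the local estimates. Section \ref{sec upper} bounds the pairing from above, Section \ref{sec lower} bounds it from below and proves Theorems \ref{thm main intro} and \ref{thm height intro}, and Section \ref{sec examples} treats the examples.

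\section{Level sets of the Green function}\label{sec level}

The goal of this section is to relate the critical height to the way a Julia set breaks into pieces (Lemma \ref{lem light}), and to show how these pieces obstruct extremal polynomials (Lemma \ref{lem cheb}).

\subsection{Green functions and their energies}\label{sec energy}
Let $K$ be a number field containing all the algebraic numbers under discussion. We write $\sum_v$ for the sum over its places with weights $[K_v:\QQ_v]/[K:\QQ]$. Put $\iota_v:=1$ if $v$ is infinite and $\iota_v:=0$ otherwise, so that $\sum_v\iota_v=1$. When only one place is involved we drop the subscript.

At an infinite place we work on $\CC$. At a finite place we work on the Berkovich affine line over $\CC_v$. There $|x-z|$ denotes the Hsia kernel, and the uniform measure on a circle $|x-a|=r$ means the Dirac mass at the boundary point of the disc $|x-a|\le r$. The Laplacian is normalized by $\Delta\log|x|=\delta_0$. We use the basic potential theory of \cite{Ransford} and \cite{BR} freely.

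A \emph{Green function} is a continuous subharmonic function $U\ge0$ such that $U(x)=\log|x|+\gamma_U+o(1)$ at infinity and $\mu_U:=\Delta U$ is supported on $\{U=0\}$. Then $U(x)=\gamma_U+\int\log|x-z|\,d\mu_U(z)$. The mutual energy of two Green functions is
\begin{equation}\label{eqn energy}
\E(U,V):=-\iint\log|x-z|\,d(\mu_U-\mu_V)(x)\,d(\mu_U-\mu_V)(z)=\int V\,d\mu_U+\int U\,d\mu_V .
\end{equation}
The last two integrals are nonnegative and differ by $\gamma_V-\gamma_U$, so $|\gamma_U-\gamma_V|\le\E(U,V)$. The energy form is positive semidefinite \cite[Props.~2.6 and 4.5]{FRL}, so $\sqrt{\E}$ satisfies the triangle inequality. If $A$ is a polynomial of degree $n\geq1$, then $A^*U:=\frac1n U\circ A$ is a Green function, and \eqref{eqn energy} gives
\begin{equation}\label{eqn pullback}
\E(A^*U,A^*V)=\tfrac1n\,\E(U,V).
\end{equation}

A polynomial $f$ of degree $d\ge2$ has the Green function $G_f:=\lim d^{-n}\log^+|f^n|$, which satisfies $f^*G_f=G_f$. Its zero set $\K_f$ is the filled Julia set. We write $\mu_f$ and $\gamma_f$ for its measure and constant term. The product formula gives $\sum_v\gamma_{f,v}=0$. We have
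\[
\langle f,g\rangle:=\sum_v\E(G_{f,v},G_{g,v}),\qquad \hcrit(f)=\sum_v\Lambda_v,\quad\text{where}\quad\Lambda_v:=\sum_{f'(c)=0}G_{f,v}(c).
\]

\subsection{Components and their masses}
Affine conjugation changes none of these quantities. So we fix a polynomial $f$ of degree $d\geq2$ and assume that $f$ is monic with $f(0)=0$. Write $G:=G_f$ and $\mu:=\mu_f$, and note that $\gamma_f=0$. Our error terms will be measured by
\[
\omega_v:=\begin{cases}\max_{1\le j\le d}\log|j|_v^{-1}&\text{if $v$ is finite,}\\ d&\text{if $v$ is infinite.}\end{cases}
\]
Since $\log\mathrm{lcm}(1,\dots,d)\le 2d$, we have $\sum_v\omega_v\le3d$.

For $s>0$ let $E_s:=\{G\le s\}$ and $\mu_s:=\Delta\max(G,s)$. Then $\mu_s$ is a probability measure on $\{G=s\}$. The set $E_s$ has a finite number $\nu(s)$ of components, and at a finite place they are closed discs. A component $U$ has \emph{mass} $m_U:=\mu(U)>0$. The polynomial $f$ maps each component $V$ of $E_s$ onto a component $U$ of $E_{ds}$ with some degree $e_V$, and
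\begin{equation}\label{eqn masses}
d\,m_V=e_V\,m_U,\qquad \sum_{V\to U}e_V=d .
\end{equation}
Put $M:=\inf\{s>0:\nu(s)=1\}$ and $R:=e^M$. We need four standard facts.

\smallskip
\noindent(a) The set $E_M$ is connected, contains $0$, and has capacity $R$. At a finite place it is the disc $|y|\le R$, and $G=\log|y|$ outside it. At an infinite place it has diameter at most $4R$. By the maximum principle, the inverse B\"ottcher coordinate $\Psi$ then satisfies $|\Psi(w)-w|\le 5R$ for $|w|>R$. Hence
\begin{equation}\label{eqn size}
|y|\le e^{\max(G(y),M)}+5\iota R,\qquad\text{and}\qquad |y|\ge e^{G(y)}-5\iota R\ \text{ if }G(y)>M .
\end{equation}

\noindent(b) The measure $\mu_s$ is the harmonic measure at $\infty$ of $\{G>s\}\cup\{\infty\}$. Thus if $u$ is subharmonic on $\Omega_0:=\{G>0\}\cup\{\infty\}$, then $u(\infty)\le\int u\,d\mu_s\le\int u\,d\mu_t$ for $s\ge t>0$.

\smallskip
\noindent(c) Let $U$ be a component of $E_{s_0}$ and let $P$ be a nonzero polynomial. For $0<s\le s_0$ we have $\mu_s(U)=m_U$. By Jensen's formula, $s\mapsto\int_U\log|P|\,d\mu_s$ is convex, and its derivative is the number of roots of $P$ in $U\cap E_s$.

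\smallskip
\noindent(d) For $x\in\K_f$, let $U_s(x)$ be the component of $E_s$ containing $x$, and let $m_s(x)$ be its mass. Then for $0<t\le M$,
\begin{equation}\label{eqn diam}
\log\operatorname{diam}U_t(x)\le\iota\log4+M-\int_t^M\frac{ds}{m_s(x)} .
\end{equation}
At a finite place this is an equality, since the logarithm of the radius of $U_s(x)$ has derivative $1/m_s(x)$. At an infinite place, the region between two level curves $\partial U_{s}(x)$ and $\partial U_{s'}(x)$ with no critical point of $G$ between them is an annulus of modulus $(s'-s)/(2\pi m_s(x))$. Gr\"otzsch's inequality therefore shows that $\log\operatorname{cap}U_s(x)$ increases at rate at least $1/m_s(x)$. Finally, the diameter of a continuum is at most $4$ times its capacity.

\smallskip
Put $J(t):=\int_t^\infty(\nu(s)-1)\,ds$.

\begin{lemma}\label{lem branching}
For all $t>0$,
\[
\Big|J(t)-J(dt)-\sum_{f'(c)=0}(G(c)-t)^+\Big|\le\omega .
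\]
Consequently $M\le2(\Lambda+\omega)$, and if $M>0$ then $J(M/d^j)\le j(\Lambda+\omega)$ for all $j\geq1$.
\end{lemma}

\begin{proof}
At an infinite place, the Riemann--Hurwitz formula gives
\[
\nu(s)-1=d\,(\nu(ds)-1)+\#\{c:G(c)>s\}
\]
for almost all $s$. Integrating over $s\ge t$ gives the claim with no error term.

At a finite place, let $V$ be a component of $E_t$ with radius $r_V$, and let $U=f(V)$ have radius $r_U$. Expanding $f$ about a point of $V$ shows that $|e_V|\,r_U/r_V\le|f'|\le r_U/r_V$ at the boundary point of $V$. Average the logarithms with the weights $m_V$. The average of $\log|f'|$ is $\log|d|+\sum_c\max(G(c),t)$. The function $\sum_V m_V\log r_V$ of $t$ has derivative $\nu(t)$ and equals $t$ for $t\geq M$, so it is $t-J(t)$. Hence the average of $\log(r_U/r_V)$ is $J(t)-J(dt)+(d-1)t$, and the claim follows.

The consequences follow from $J(M)=0$ and $J(M/d)\ge M-M/d\geq M/2$.
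\end{proof}

In particular,
\begin{equation}\label{eqn M global}
M(f):=\sum_vM_v\le 6H(f).
\end{equation}

Let $\|a\|$ be the distance from $a$ to the nearest integer. For an integer $k\ge0$ put
\[
Q_k(s):=\sum_U\|k\,m_U\|,
\]
where $U$ runs over the components of $E_s$. Note that $Q_k\le k$, and that $Q_k\le Q_n+Q_{n-k}$ for $n\geq k$.

\begin{lemma}\label{lem light}
For all $k\ge1$ we have $\displaystyle\int_0^MQ_k(s)\,ds\ge\frac{\Lambda-\omega}{2d}$.
\end{lemma}

\begin{proof}
For $q\ge1$ put $T_q(s):=\sum_U\min(q\,m_U,1)$ and $\Theta(q):=\int_0^\infty(T_q(s)-1)\,ds$. The integrand lies in $[0,q]$ and vanishes for $s>M$. If $f$ maps $V$ onto $U$, then \eqref{eqn masses} gives
\[
\min(dq\,m_V,1)=\min(e_Vq\,m_U,1)\ge e_V\min(q\,m_U,1)-(e_V-1).
\]
Summing over the components $V$ of $E_s$, we find that
\[
T_{dq}(s)-1\ge d\,(T_q(ds)-1)+(\nu(s)-1)-d\,(\nu(ds)-1).
\]
Integrate over $s\ge t$, apply Lemma \ref{lem branching}, and let $t\to0$. This gives $\Theta(dq)-\Theta(q)\ge\Lambda-\omega$.

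Now take $q=2k$. Only the components with $2k\,m_U<1$ contribute to $T_{dq}(s)-T_q(s)$, and each of them contributes at most $2dk\,m_U=2d\|k\,m_U\|$. Hence $T_{dq}-T_q\le 2d\,Q_k$.
\end{proof}

\begin{lemma}\label{lem cheb}
Let $P$ be a polynomial of degree $n\ge0$ with leading coefficient $b$. Let $t>0$, and put $\eta:=\int(\log|P|-nG)^+\,d\mu_t$. Then $\log|b|\le\eta$, and for all $s_0> t$,
\[
\log|b|+\tfrac18(s_0-t)\,Q_n(s_0)\le2\eta .
\]
\end{lemma}

\begin{proof}
The function $\chi:=\log|P|-nG$ is subharmonic on $\Omega_0$, and $\chi(\infty)=\log|b|$. So (b) gives $\log|b|\le\eta$. Applying (b) to $\chi$ and $\chi^+$, we also get
\begin{equation}\label{eqn L1}
\int|\chi|\,d\mu_s=2\int\chi^+d\mu_s-\int\chi\,d\mu_s\le2\eta-\log|b|\qquad(s\ge t).
\end{equation}
Let $U$ be a component of $E_{s_0}$. By (c), the function $F_U(s):=\int_U\chi\,d\mu_s$ is convex on $[t,s_0]$, and its slopes lie in $\ZZ-n\,m_U$. Thus they have absolute value at least $q:=\|n\,m_U\|$. If $q>0$, it follows that the set where $|F_U|<y$ has length at most $4y/q$. So the mean of $|F_U|$ over $[t,s_0]$ is at least $q(s_0-t)/8$. Sum over $U$ and compare with \eqref{eqn L1}.
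\end{proof}

\section{Common preperiodic points}\label{sec upper}

In this section we show that many common preperiodic points force the pairing to be small. Inequalities of this shape appear in \cite{DKY, AY, GY}, where they come from the quantitative equidistribution theorem of \cite{FRL}. We need a version in terms of $H(f)$ with no further loss in the degree, so we argue with Vandermonde determinants. For a tuple $X=(x_i)$ write $\Van(X):=\prod_{i<j}(x_j-x_i)$. Let $D_f(N)$ be the supremum of $\log|\Van(X)|$ over all $N$-tuples in $\K_f$. The next lemma refines an estimate of Benedetto \cite{Benedetto}.

\begin{lemma}\label{lem fekete}
With $f$ as in Section \ref{sec level}, for all $N\geq 2$ we have
\[
D_f(N)\ll N\Big(1+\frac{\log N}{\log d}\Big)(\Lambda+\omega).
\]
\end{lemma}

\begin{proof}
Let $j$ be the least positive integer with $d^j\ge N$. We first show that
\begin{equation}\label{eqn fekete}
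2D_f(N)\le\iota N^2\log4+NM+4Nj(\Lambda+\omega).
\end{equation}
If $M=0$ this follows from (a), so assume $M>0$ and put $t:=M/d^j$. For $x,x'\in\K_f$, \eqref{eqn diam} gives
\[
\log|x-x'|\le\iota\log 4+M-\int_t^M\frac{\mathbf 1[U_s(x)=U_s(x')]}{m_s(x)}\,ds .
\]
Let $X$ be an $N$-tuple with $n_U$ entries in the component $U$. Summing over ordered pairs gives
\[
2\log|\Van(X)|\le\iota N^2\log4+N^2t+\int_t^M\Big(N(N-1)-\sum_U\frac{n_U(n_U-1)}{m_U}\Big)ds .
\]
If $\nu'\le\nu(s)$ components are occupied, then by Cauchy--Schwarz the inner sum is at least $(N-\nu')^2$. Since $\nu(s)\geq2$ for $s<M$, the integrand is at most $2N\nu(s)\le4N(\nu(s)-1)$. Now \eqref{eqn fekete} follows from Lemma \ref{lem branching}.

This proves the lemma at a finite place. It also proves it at an infinite place when $N\le d$, because there $\omega=d$.

Next let the place be infinite, and suppose that $N=ad^j$ with $1\le a\le d$. Choose a $d$-tuple and an $a$-tuple in $\K_f$ maximizing $|\Van|$, and let $L_i$ and $L_i'$ be their Lagrange interpolation polynomials. By maximality, these are bounded by $1$ on $\K_f$. The $N$ products
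\[
L_{i_0}(x)\,L_{i_1}(f(x))\cdots L_{i_{j-1}}(f^{j-1}(x))\,L'_{i_j}(f^j(x))
\]
have degree less than $N$ and are bounded by $1$ on $\K_f$. Since $f$ is monic, their coefficient matrix has determinant of absolute value $\exp(-j\frac Nd D_f(d)-\frac Na D_f(a))$, where $D_f(1):=0$. Evaluating them at an $N$-tuple and applying Hadamard's inequality gives
\[
D_f(N)\le\tfrac N2\log N+j\tfrac NdD_f(d)+\tfrac NaD_f(a),
\]
which is the desired bound. For general $N$, choose $ad^j\in(N/2,N]$ and use the fact that $D_f(N)/\binom N2$ is nonincreasing.
\end{proof}

\begin{prop}\label{prop upper}
If $f,g\in\Qbar[x]$ have degrees $d_1,d_2\ge2$ and at least $N\ge2$ common preperiodic points, then
\[
N\,\langle f,g\rangle\ll\Big(1+\frac{\log N}{\log d_1}\Big)H(f)+\Big(1+\frac{\log N}{\log d_2}\Big)H(g).
\]
\end{prop}

\begin{proof}
We may assume that $N=2r$ is even. Let $S$ be a set of $N$ common preperiodic points, so that $S\subseteq\K_f\cap\K_g$ at every place. For $r$-tuples $X$ and $Y$, Sylvester's determinant identity (a Pl\"ucker relation) reads
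\[
\Van(S)\Van(X\cup Y)=\sum_{I\subseteq S,\ |I|=r}\pm\Van(X\cup I)\,\Van(Y\cup(S\setminus I)).
\]
If $X\subseteq\K_f$ and $Y\subseteq\K_g$, it follows that
\begin{equation}\label{eqn plucker}
\log|\Van(S)|+\log|\Van(X\cup Y)|\le\iota N\log2+D_f(N)+D_g(N).
\end{equation}
This also holds for Berkovich points, as one sees by lifting them to classical points in general position over a complete extension of $\CC_v$.

Choose the entries of $X$ and $Y$ independently with laws $\mu_f$ and $\mu_g$. By \eqref{eqn energy}, the expected value of $\log|\Van(X\cup Y)|$ is
\[
-\binom r2(\gamma_f+\gamma_g)+\frac{r^2}2\big(\E(G_f,G_g)-\gamma_f-\gamma_g\big).
\]
Now sum \eqref{eqn plucker} over all places. The product formula removes $\Van(S)$, $\gamma_f$, and $\gamma_g$. It also shows that $\sum_vD_{f,v}(N)$ and $\sum_vD_{g,v}(N)$ are invariant under affine conjugation, so Lemma \ref{lem fekete} applies to both.
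\end{proof}

\section{Near symmetries}\label{sec lower}

We keep $f$ as in Section \ref{sec level} and write $H:=H(f)$. In this section we show that a polynomial which nearly preserves $G$ at all places is algebraically related to $f$.

\subsection{Defect and contact}
The \emph{defect} of a nonconstant polynomial $A$ is $e(A):=\sum_ve_v(A)$, where $e_v(A):=\E(G_v,A^*G_v)$. From \eqref{eqn pullback} and the triangle inequality we get
\begin{equation}\label{eqn defect}
e(f\circ A)=e(A),\qquad e(A\circ f)=\frac{e(A)}d,\qquad\sqrt{e(A\circ B)}\le\sqrt{e(B)}+\sqrt{e(A)/\deg B}.
\end{equation}
In the same way, $e(\ell^{-1})=e(\ell)$ if $\ell$ has degree $1$. If $\deg g\geq2$, then comparing $G$ and $g^*G$ with $G_g=g^*G_g$ gives
\begin{equation}\label{eqn e(g)}
e(g)\le(1+2^{-1/2})^2\langle f,g\rangle\le3\langle f,g\rangle .
\end{equation}

Let $A$ have degree $n$ and leading coefficient $a$. The function $\phi_A:=(G\circ A-nG)^+$ is continuous, and it is subharmonic on $\Omega_0$. By (b) and \eqref{eqn energy}, for all $s>0$ we have
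\begin{equation}\label{eqn phi}
\int\phi_A\,d\mu_s\le\int G\circ A\,d\mu\le n\,e_v(A),\qquad\big|\log|a|\big|=n|\gamma_{A^*G}|\le n\,e_v(A).
\end{equation}

Two polynomials $A,A'$ of degree $n$, with leading coefficients $a,a'$, have \emph{contact} $k$ if $A/a-A'/a'$ is nonzero of degree $n-k$. If $k<n$, then $f\circ A$ and $f\circ A'$ also have contact $k$. Moreover, a contact $k<n$ is unchanged when $A$ and $A'$ are conjugated by a translation.

\begin{prop}\label{prop contact}
Let $A,A'$ have degree $n$ and contact $k\le n/2$. Put $\ve:=n(e(A)+e(A'))$ and $Y:=kM(f)/n$. Then
\begin{enumerate}
\item $H\ll d\log n\,(\ve+Y+1)$, and
\item $\ve\gg\exp(-2Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\beta$ be the leading coefficient of $P:=A/a-A'/a'$. Fix a place, let $\ve_v:=n(e_v(A)+e_v(A'))$, and put
\[
\psi:=\phi_A+\phi_{A'}+\big|\log|a|\big|+\big|\log|a'|\big|.
\]
Then $\int\psi\,d\mu_t\le2\ve_v$ by \eqref{eqn phi}. If $t\ge M/n$, then \eqref{eqn size} shows that
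\begin{equation}\label{eqn A size}
\max(|A/a|,|A'/a'|)\le e^{nt+\psi}\big(1+5\iota Re^{-nt}\big)\qquad\text{on }\{G=t\}.
\end{equation}

(1) Take $t=M/n$. (If $M=0$, let $t$ decrease to $0$.) By \eqref{eqn A size}, the quantity $\eta$ of Lemma \ref{lem cheb} is at most $kt+2\ve_v+3\iota$ for both $P$ and $A/a$. Put
\[
X_v:=4(kt+2\ve_v+3\iota)-\log|\beta|\ge0.
\]
Apply Lemma \ref{lem cheb} to both polynomials and add the results. Since $Q_k\le Q_n+Q_{n-k}$, we get $Q_k(s)\le16X_v/s$ for $s\ge2t$. For $s<2t$ we use $Q_k\le k$. Lemma \ref{lem light} now gives
\[
\frac{\Lambda_v-\omega_v}{2d}\le\frac{2kM_v}n+16X_v\log n .
\]
By the product formula, $\sum_vX_v=4(Y+2\ve+3)$. Summing over $v$ proves (1).

(2) At a finite place, the choice of $t$ above gives $\log|\beta|\le kM/n+2\ve_v$. At an infinite place, let $m\geq1$ be an integer. The difference of $m$th powers $(A/a)^m-(A'/a')^m$ has degree $mn-k$ and leading coefficient $m\beta$. Take $t=(M+\log m)/n$. Then \eqref{eqn A size} bounds this polynomial by $2e^5e^{m(nt+\psi)}$ on $\{G=t\}$, so Lemma \ref{lem cheb} gives
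\[
\log|m\beta|\le\tfrac kn(M+\log m)+2m\ve_v+6 .
\]
Summing over all places and using $k\le n/2$, we obtain $\frac12\log m\le Y+2m\ve+6$. The choice $m=\lceil\exp(2Y+14)\rceil$ gives $\ve\ge1/(2m)$.
\end{proof}

\begin{cor}\label{cor contact}
There is an absolute constant $C_1\geq2$ with the following property. In Proposition \ref{prop contact}, suppose that either $Y\ll\ve+1$ or $n/\log n\ge C_1kd$. Then
\[
e(A)+e(A')\gg\frac{H}{d\,n\log n}.
\]
\end{cor}

\begin{proof}
Suppose that $Y\ll\ve+1$. Then either $\ve\ge1$ or $Y\ll1$, so $\ve\gg1$ by (2). Hence (1) gives $H\ll \ve\, d\log n$.

If $n/\log n\ge C_1kd$, then \eqref{eqn M global} and (1) give $Y\le 6kH/n\ll(\ve+Y+1)/C_1$. For large $C_1$ this implies $Y\le\ve+1$.
\end{proof}

\subsection{Polynomials with high contact}
Corollary \ref{cor contact} already gives a polynomial bound in Theorem \ref{thm main intro}. To reach the exponent $4$ we must verify $Y\ll\ve+1$ in one borderline case. There we gain from the fact that $f$ is very flat near a critical point.

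\begin{lemma}\label{lem crit}
Suppose that $M>3\iota$. Then $f$ has a critical point $c$ whose distance to every root of $f$ is $Re^{O(\omega)}$. Consequently there is a radius $r=Re^{O(\omega)}$ such that for $|y-c|<r$,
\begin{equation}\label{eqn flat}
\log|f(y)|=\log|f(c)|+O(\iota),\qquad|f(y)-f(c)|\le2^\iota|f(c)|\,\frac{|y-c|^2}{r^2}.
\end{equation}
\end{lemma}

\begin{proof}
At an infinite place, $M=G(c)$ for some critical point $c$. By \eqref{eqn size} we have $|f(c)|\ge R^d/2$. The distance from $c$ to each root is at most $4R$, so each of these distances is at least $4^{-d}R$.

Let the place be finite. For $s$ slightly less than $M$, each component of $E_s$ contains a root of $f$. Hence the set of roots has diameter $R$. For a closed disc $B$ of radius $\rho$ containing a root, let $\psi(B)$ be the value of $\log(\rho|f'|/|f|)$ at its boundary point. Expanding $f$ about that root shows that $-\omega\le\psi(B)\le0$. As $B$ grows, the derivative of $\psi$ with respect to $\log\rho$ is the integer
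\[
\tau(B):=1+\#\{\text{critical points in }B\}-\#\{\text{roots in }B\}.
\]

We claim that some critical point has all its distances to the roots in $[Re^{-\omega},Re^\omega]$. If not, then for some $\omega'>\omega$, each critical point is either within $Re^{-\omega'}$ of a root or farther than $Re^{\omega'}$ from all of them. Then $\tau$ is constant on the discs about the roots with radius in $[R,Re^{\omega'}]$, and the bounds on $\psi$ force $\tau=0$ there.

Now let $B$ have radius in $(Re^{-\omega'},R]$, and cover its roots by $j$ disjoint discs $B_i$ of slightly smaller radius. These discs contain all the critical points in $B$, so $\sum_i\tau(B_i)=\tau(B)+j-1$. At radius $R$ we have $j\ge2$. Hence there is a nested family of discs, with radii running from $R$ down to $Re^{-\omega'}$, along which $\tau\ge1$. So $\psi$ varies by at least $\omega'$, a contradiction.

Finally, let $r$ be the distance from $c$ to the nearest root, divided by $d$ if the place is infinite. The first part of \eqref{eqn flat} follows by factoring $f$. The second follows from the Schwarz lemma, since $f'(c)=0$.
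\end{proof}

\begin{prop}\label{prop high}
There is an absolute constant $d_0$ with the following property. If $d\ge d_0$ and $\wt f$ is a monic polynomial of degree $d$ having contact $k\ge\sqrt d$ with $f$, then
\[
\frac kd\,M(f)\ll d^2e(\wt f)+d .
\]
\end{prop}

\begin{proof}
Put $\kappa:=k/d\geq d^{-1/2}$ and $P:=f-\wt f$, and let $\beta$ be the leading coefficient of $P$. The polynomial $W:=f\circ f-f\circ\wt f$ has degree $d^2-k$ and leading coefficient $d\beta$. Put
\[
\ve_v:=d\,e_v(\wt f),\qquad\theta_v:=\omega_v+\sqrt d\,\log^+|d|_v^{-1}.
\]
Then $\sum_v\theta_v\le4d$. By the product formula, it suffices to prove that at each place
\begin{equation}\label{eqn high goal}
\log|d\beta|\le-\tfrac1{12}\kappa M+O(d\ve_v+\theta).
\end{equation}

Write $\phi:=\phi_{\wt f}$ and $\chi:=\log|W|-(d^2-k)G$. By \eqref{eqn size},
\begin{equation}\label{eqn W size}
\log|W|\le d^2G+d\phi+3\iota\qquad\text{on }\{G\ge M/d^2\}.
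\end{equation}
Taking $t=M/d^2$ in Lemma \ref{lem cheb} (or letting $t\to0$ if $M=0$), we get
\begin{equation}\label{eqn eta}
\log|d\beta|\le\eta:=\int\chi^+d\mu_{t}\le\kappa M/d+d\ve_v+3\iota .
\end{equation}
This proves \eqref{eqn high goal} if $\kappa M\ll\theta$. So we may assume that $\kappa M>C_2\theta$ for a large absolute constant $C_2$. Put
\[
R_1:=R^{1+\kappa/4},\qquad\rho:=R_1^{1-\kappa},\qquad\text{so that}\qquad(1-\kappa)M\le\log\rho\le(1-\tfrac34\kappa)M.
\]
Below we write $y=f(x)$ and $y'=\wt f(x)=y-P(x)$. For a measure $\sigma$ in the $y$-plane we write $\wt\sigma:=\frac1df^*\sigma$.

\smallskip
\emph{Step 1: $|P|$ is rarely much larger than $\rho$.} Let $\sigma_1$ be the uniform measure on $|y|=R_1$. We claim that
\begin{equation}\label{eqn P small}
\int\log^+(|P|/\rho)\,d\wt\sigma_1\ll\kappa M/d+d\ve_v+\theta .
\end{equation}
The measure $\wt\sigma_1$ is the harmonic measure at $\infty$ of $\{|f|>R_1\}$, which is contained in $\{G>M/d\}$. Thus $\int u\,d\wt\sigma_1\le\int u\,d\mu_{M/d}$ for every $u$ subharmonic on $\Omega_0$. On the support of $\wt\sigma_1$, \eqref{eqn size} gives $dG(y)=d\log R_1+O(\iota)$.

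On $\{G=M/d\}$ we have $\log|P|\le M+\phi+3\iota$. Take $u=(\log|P|-(d-k)G-\kappa M)^+$, and write $X:=\log(|P|/R_1)$. We find that
\begin{equation}\label{eqn X}
\int(X+\kappa^2M/4)^+\,d\wt\sigma_1\le\ve_v+O(\iota).
\end{equation}
At a point where $X>-\kappa^2M/8$, we have
\[
\log(|P|/\rho)=(X+\kappa^2M/4)+\kappa M\le\tfrac9\kappa\,(X+\kappa^2M/4).
\]
At a point where $X\le-\kappa^2M/8$, both $|P|/R_1$ and $R/R_1$ are less than $|d|$ if the place is finite, and less than $1/(100d)$ if it is infinite. The roots $z_i$ of $f$ satisfy $|z_i|\le4^\iota R$. So the linear term, which is approximately $-dP/y$, dominates in the expansion of
\[
\frac{f(y')}{f(y)}-1=\prod_i\Big(1-\frac{P}{y-z_i}\Big)-1.
\]
Hence $\log|W|\ge\log|d|+X+d\log R_1-O(\iota)$ at such a point, and so $\log(|P|/\rho)\le\chi+O(\theta)$. Combining the two cases with \eqref{eqn eta} and \eqref{eqn X} proves \eqref{eqn P small}.

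\smallskip
\emph{Step 2: $W$ is small near a critical point.} Let $c$ and $r$ be as in Lemma \ref{lem crit}. Then
\[
\log(r/\rho)\ge\tfrac34\kappa M-O(\omega)>0.
\]
Let $\sigma$ be the uniform measure on $|y-c|=\rho$. On its support, \eqref{eqn size} and \eqref{eqn flat} give $dG(y)=G(f(y))=\log|f(c)|+O(\iota)$, and hence $G(y)=M+O(\omega)$. On the support of $\wt\sigma$ we have
\[
\log|W|\le dG(y)-2\log(r/\rho)+2\log^+(|P|/\rho)+d\phi+O(\iota).
\]
Indeed, if $|y'-c|<r$, this follows by applying \eqref{eqn flat} to both $y$ and $y'$. Otherwise $\max(\rho,|P|)\ge r/2^\iota$, and it follows from \eqref{eqn W size}. Since $\chi=\log|W|-dG(y)+\kappa G(y)$, we conclude that
\begin{equation}\label{eqn chi small}
\chi\le-\tfrac12\kappa M+2\log^+(|P|/\rho)+d\phi+O(\omega)\qquad\text{on the support of }\wt\sigma.
\end{equation}
The average of $\log^+(|P|/\rho)$ over the fiber $f^{-1}(y)$ is a nonnegative subharmonic function of $y$, and $\sigma$ is supported in $|y|\le R_1/2^\iota$. So by the Poisson formula, \eqref{eqn P small} also holds with $\wt\sigma$ in place of $\wt\sigma_1$.

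\smallskip
\emph{Step 3: comparison with $\infty$.} Let $\Gamma(z,y)$ be the Green kernel of the domain $\Omega:=\{G>M/d\}\cup\{\infty\}$, so that $\Gamma(z,\infty)=G(z)-M/d$. Let $y$ lie in the support of $\sigma$. Then $\Gamma(z,y)+\log|z-y|-\Gamma(z,\infty)$ is harmonic in $z\in\Omega$, and its boundary values are at most $M+O(\omega)$. Hence, for $z$ in the support of $\sigma$,
\[
\int\Gamma(z,y)\,d\sigma(y)\le M-\log\rho+O(\omega)+\Gamma(z,\infty)\le3\,\Gamma(z,\infty).
\]
In the last step we used $M-\log\rho\le M$ and $\Gamma(z,\infty)\ge\frac45M$, which holds when $d_0$ and $C_2$ are large. By the maximum principle, $\int\Gamma(z,y)\,d\sigma(y)\le3\,\Gamma(z,\infty)$ for all $z\in\Omega$.

A nonnegative superharmonic function is an increasing limit of Green potentials. Averaging over the fibers of $f$, we deduce that $\int S\,d\wt\sigma\le3S(\infty)$ for every nonnegative superharmonic function $S$ on $f^{-1}(\Omega)=\{G>t\}\cup\{\infty\}$.

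Apply this first to the harmonic function with boundary values $\phi$. This function majorizes $\phi$, so $\int\phi\,d\wt\sigma\le3\ve_v$. Next let $u\geq0$ be the harmonic function with boundary values $\chi^+$, so that $u(\infty)=\eta$, and apply it to $S=u-\chi$. We get $-\int\chi\,d\wt\sigma\le3(\eta-\log|d\beta|)$. Together with \eqref{eqn eta}, \eqref{eqn P small}, and \eqref{eqn chi small}, this gives
\[
\log|d\beta|\le\eta+\frac13\int\chi\,d\wt\sigma\le-\tfrac16\kappa M+O(\kappa M/d+d\ve_v+\theta).
\]
For large $d_0$ this implies \eqref{eqn high goal}.
\end{proof}

The \emph{center} of a polynomial is the mean of its roots. We call an affine map $\ell$ a \emph{symmetry} of $f$ if it fixes the center of $f$ and satisfies $f\circ\ell=\ell^d\circ f$, where $\ell^d$ is the $d$th iterate. This notion is invariant under conjugation.

\begin{prop}\label{prop affine}
If an affine map $\ell$ is not a symmetry of $f$, then $e(\ell)\gg H/(d^3\log d)$.
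\end{prop}

\begin{proof}
We first find the contact $k$ of $f^j$ and $f^j\circ\ell$ for $j\ge2$. If $\ell$ moves the center of $f$, which is also the center of $f^j$, then $k=1$.

Otherwise, translate the center to $0$ for a moment. Then $\ell(x)=\lambda x$ and $f=\sum a_ix^{d-i}$ with $a_0=1$ and $a_1=0$. The polynomial
\[
\wt f:=\ell^{-d}\circ f\circ\ell=\sum a_i\lambda^{-i}x^{d-i}
\]
is monic and different from $f$, so it has some contact $k\le d$ with $f$. Since $f^{j-1}(y)=y^{d^{j-1}}(1+O(y^{-2}))$ as a series in $1/y$, the polynomials $f^j$ and $f^j\circ\ell$ also have contact $k$.

We apply Corollary \ref{cor contact} to $A=f^j$ and $A'=f^j\circ\ell$, which have $e(A)=0$ and $e(A')=e(\ell)$. If $d$ is bounded, a bounded $j$ satisfies $d^j/\log d^j\ge C_1kd$, and we are done. If $d$ is large and $k<\sqrt d$, then $j=2$ satisfies this condition.

Finally, suppose that $d$ is large and $k\ge\sqrt d$, and take $j=2$. By \eqref{eqn defect} we have $e(\ell^{-d})\le d^2e(\ell)$, and so
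\[
e(\wt f)\le(1+\sqrt d)^2e(\ell)\le3d\,e(\ell).
\]
Proposition \ref{prop high} then gives $Y=kM(f)/d^2\ll d^2e(\ell)+1=\ve+1$. So Corollary \ref{cor contact} applies again.
\end{proof}

\subsection{Main results}
We now drop the normalization of $f$. Say that $g$ is \emph{related} to $f$ if $f\circ g=\ell\circ g\circ f$ for some symmetry $\ell$ of $f$. This relation is familiar from the classical study of polynomials with the same Julia set \cite{BE, Beardon}.

\begin{lemma}\label{lem related}
Let $f,g\in\CC[x]$ have degrees $d_1,d_2\ge2$. If $g$ is related to $f$, then the pair is special.
\end{lemma}

\begin{proof}
Translate the center of $f$ to $0$, so that $\ell(x)=\lambda x$. If $f=ax^{d_1}$, then $a\,g(x)^{d_1}=\lambda g(ax^{d_1})$. Comparing the second highest terms shows that $g$ is a monomial.

Otherwise $\lambda$ is a root of unity, and the complex Green function satisfies $G_f\circ\ell=G_f$. Then $U:=g^*G_f$ satisfies $U\circ f=d_1U$, and $U-G_f$ is bounded. Hence $U=G_f$, and therefore $G_g=G_f$. Two complex maps with the same equilibrium measure have the same preperiodic points, unless both are conjugate to power maps \cite[Thm.~2.1]{DM1}. So $\preper(f)=\preper(g)$.
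\end{proof}

By Lemma \ref{lem related}, Theorem \ref{thm height intro} follows from the next statement, applied to $(f,g)$ and to $(g,f)$.

\begin{thm}\label{thm height}
Let $f,g\in\Qbar[x]$ have degrees $d_1,d_2\in[2,d]$, and suppose that $g$ is not related to $f$. Then $\langle f,g\rangle\gg H(f)/(d^5(\log d)^2)$. If $d_1=d_2=d$, then $\langle f,g\rangle\gg H(f)/(d^4\log d)$.
\end{thm}

\begin{proof}
Normalize $f$ as before. Suppose first that $d_1=d_2=d$. By \eqref{eqn e(g)} it suffices to bound $e(g)$ from below.

If $g=\ell\circ f$ with $\ell$ affine, then $\ell$ is not a symmetry, since otherwise $f\circ g=\ell^{d-1}\circ g\circ f$. So $e(g)=e(\ell)/d\gg H/(d^4\log d)$ by Proposition \ref{prop affine}.

If $g$ is not of this form, then $f$ and $g$ have contact $k<d$. Let $n=d^j$ be the least power of $d$ with $n/\log n\ge C_1d^2$, so that $n\ll d^3$. Corollary \ref{cor contact}, applied to $f^j$ and $f^{j-1}\circ g$, gives $e(g)\gg H/(d^4\log d)$.

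For general degrees, put $A:=g\circ f$, $A':=f\circ g$, and $D:=d_1d_2$. By \eqref{eqn defect} and \eqref{eqn e(g)}, both $e(A)$ and $e(A')$ are at most $3\langle f,g\rangle$. If $A'=\ell\circ A$ with $\ell$ affine, then $\ell$ is not a symmetry, and
\[
e(\ell)=D\sum_v\E(A^*G_v,A'^*G_v)\le12D\,\langle f,g\rangle .
\]
So the result follows from Proposition \ref{prop affine}.

Otherwise $A$ and $A'$ have contact $k<D$. Choose the least $j$ such that $n:=Dd_1^j$ satisfies $n/\log n\ge C_1Dd_1$. Then $n\ll d^4\log d$, and Corollary \ref{cor contact} applied to $f^j\circ A$ and $f^j\circ A'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main intro}]
The nonzero preperiodic points of a monomial form a coset of the group of roots of unity. So if $f$ and $g$ are simultaneously conjugate to monomials, they share just one preperiodic point. Otherwise the pair is not special, and by Lemma \ref{lem related} neither polynomial is related to the other. Let $S$ be a set of $N\geq2$ common preperiodic points.

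The only affine map $\ell$ which could relate $g$ to $f$ is determined by the center of $f$ and the two leading coefficients. Thus being related is a Zariski closed condition, defined over $\QQ$, on pairs of given degrees. Consider the $\Qbar$-algebra generated by $S$ and the coefficients of $f$ and $g$. Invert the leading coefficients, the differences of distinct points of $S$, and two nonzero elements witnessing that neither polynomial is related to the other. The resulting algebra is finitely generated, so it has a homomorphism to $\Qbar$. Specializing, we may assume that $f,g\in\Qbar[x]$.

Now combine Proposition \ref{prop upper} with Theorem \ref{thm height}, applied in both orders. If both degrees equal $d$, we get $N\ll d^4(\log d+\log N)$, and hence $N\ll d^4\log d$. In general we get $N\ll d^5(\log d)^2\log N$, and hence $N\ll d^5(\log d)^3$.
\end{proof}

\section{Examples in every odd degree}\label{sec examples}

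Doyle and Hyde \cite[Prop.~1.8]{DH} use pairs $f$ and $f+1$ which preserve a set of about $d$ integers. Since $f$ and $f+1$ have the same fibers, taking preimages multiplies the number of common preperiodic points by about $d$. Our pairs have second iterates which differ by a constant, so we can take preimages twice.

Let $d=2m+1$, $p$, $f$, and $g$ be as in Theorem \ref{thm example intro}. Since $g-1$ is odd, we have $g(-x)=2-g(x)$. Therefore
\begin{equation}\label{eqn second iterate}
f^2(x)=-g(-g(x))=g^2(x)-2 .
\end{equation}
At the place $p$ we have $G_f=G_g=\log|x|+M$ for $|x|\ge1$, where $M:=(\log p)/(d-1)$. The polynomial $\prod(x-i)$ is separable modulo $p$, and $p\nmid d$. So every critical point $c$ of $g$ satisfies $|c|\le1$ and $|g(c)|=p$, and hence $G_g(c)=M$. In particular, no critical point of $g$ is preperiodic, and $\hcrit(g)\ge\log p$.

\begin{proof}[Proof of Theorem \ref{thm example intro}]
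Let $T:=\{2-m,\dots,m\}$. This set has $d-2$ elements, and it satisfies $g(T)=\{1\}\subseteq T$ and $2-T=T$. Put $S:=g^{-2}(T)$. The points of $T$ are preperiodic for $g$, so they are not critical values of $g^2$. Hence $|S|=d^2(d-2)$.

Since $g(T)\subseteq T$, we have $g(S)=g^{-1}(T)\subseteq S$. Since $g(-x)=2-g(x)$, we also have
\[
f(S)=-g^{-1}(T)=g^{-1}(2-T)=g^{-1}(T)\subseteq S .
\]
Finally, suppose that $\preper(f)$ and $\preper(g)$ were the same set $Z$. Then \eqref{eqn second iterate} would give $Z=f^2(Z)=g^2(Z)-2=Z-2$. This is impossible, because $Z$ is bounded and nonempty.
\end{proof}

\begin{prop}\label{prop sharp}
For each odd $d\geq 3$ and all sufficiently large primes $p$, the pair above is not special and satisfies $\langle f,g\rangle\le10\,\hcrit(g)/d^4$.
\end{prop}

\begin{proof}
The pair is not special, because $\preper(f)\neq\preper(g)$ and $g$ has a critical point which is not preperiodic.

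At primes other than $p$, both polynomials have good reduction and the local energy vanishes. At the infinite place, conjugation by $x\mapsto p^{1/(d-1)}x$ turns $g$ and $f$ into polynomials which tend to $x^d$ and $-x^d$ as $p\to\infty$. Their Green functions converge uniformly to $\log^+|x|$, so the local energy tends to $0$.

At the place $p$, put $U(y):=G_f(y-2)$. By \eqref{eqn second iterate} we have $G_f=(g^2)^*U$, so \eqref{eqn pullback} gives
\[
\E(G_f,G_g)=\E(U,G_g)/d^2.
\]
Both $U$ and $G_g$ are at most $M$ on the unit disc. The measure $\mu_g$ gives mass $1/d$ to each of the discs $|y-i|\le1/p$ with $|i|\le m$, and $G_g\le M/d$ on these discs. The same holds for $\mu_U$ and $U$, with the centers shifted by $2$. The two families have $d-2$ discs in common, so each integral in \eqref{eqn energy} is at most $2M/d+M/d$. Therefore, as $p\to\infty$,
\[
\langle f,g\rangle\le\frac{6\log p}{d^3(d-1)}+o(1)\le\frac{9\,\hcrit(g)}{d^4}+o(1).
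\]
Since $\hcrit(g)\ge\log p$, the result follows.
\end{proof}

\end{document}
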